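\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Degenerate Monge--Amp\`ere equations of finite type]{Smoothness of weak solutions of degenerate Monge--Amp\`ere equations of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of H\"ormander's theorem for convex solutions of
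\[
\det D^2u=k(x,u,Du)
\]
in every dimension $n\ge2$, where $k$ is smooth and nonnegative. A $C^{1,1}$ solution with $n-1$ principal curvatures bounded away from zero is $C^\infty$ near every point at which $k$ has finite type in the null directions of $u$. Neither the curvature condition nor the type condition can be omitted, and $k$ need not be comparable to a model function. If $k=k_0(x)g(x,u,Du)$ with $g>0$ and $k_0$ of finite type on all lines, no a priori regularity is needed: a strictly convex Alexandrov solution is smooth near any point at which it grows quadratically on a hyperplane. In the plane, every Alexandrov solution of such an equation is smooth except at points where its second differential exists and vanishes. These results extend finite type theorems of Guan, of Guan and Sawyer, and of Rios, Sawyer and Wheeden.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General Comments}
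This paper concerns the interior smoothness of convex weak solutions of
\begin{equation}\label{MA}
\det D^2u=k(x,u,Du)
\end{equation}
in an open convex set $\Omega\subset\R^n$, $n\ge2$. The function $k(x,z,p)$ is $C^\infty$ and nonnegative. Strictly convex solutions are smooth where $k>0$, and we ask when smoothness survives at the zeros of $k$.

This question is one of the origins of the regularity theory for degenerate equations with rough coefficients, which was developed by Sawyer and Wheeden \cite{SW1} and extended to quasilinear equations by Monticelli, Rodney and Wheeden \cite{MRW1,MRW2}. The link is the partial Legendre transform. If $n=2$ and $k=k(x)$, then $v=x_1$, regarded as a function of $y=u_{x_1}$ and $t=x_2$, solves
\[
\partial_y\big(k(v,t)\,\partial_yv\big)+\partial_t^2v=0 .
\]
This equation belongs to the class studied in \cite{MRW2}, with degeneracy matrix $Q=\diag(k(v,t),1)$. The Harnack and H\"older estimates of \cite{SW1,MRW2} apply once a family of balls adapted to $Q$ is known to be doubling and to carry Sobolev and Poincar\'e inequalities. Here, however, $Q$ depends on the unknown solution. For this reason the applications to \eqref{MA} have imposed structural conditions on $k$. What one would like is a condition as simple as H\"ormander's \cite{H}.

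There is a natural candidate. If $D^2u(x_0)$ has rank $n-1$ and its kernel is spanned by $e$, then the principal part of the linearized operator at $x_0$ is a multiple of $\partial_e^2$. The role of the bracket condition should then be played by the requirement that
\begin{equation}\label{ft}
s\longmapsto k\big(x_0+se,\ u(x_0)+s\,Du(x_0)\cdot e,\ Du(x_0)\big)
\end{equation}
does not vanish to infinite order at $s=0$. We prove that this condition suffices in all dimensions, already for $C^{1,1}$ solutions (Theorem \ref{T11}). For example, if $k=k(x)$ is real analytic and its zero set contains no line segment, then every $C^2$ solution is smooth on the set where its Hessian has rank at least $n-1$. For such $k$ we can also treat Alexandrov solutions with no assumed regularity (Theorems \ref{Tweak} and \ref{Tplane}).

The proof obtains the relevant geometry from the equation. At the points we consider, the sections of $u$ are needles. If a needle has length $r$ and $k$ has maximum $\kappa$ along it, then its width is $O(r\sqrt\kappa)$. Since $\sqrt k$ is Lipschitz, $k$ varies across the needle by only $O(r\kappa)$. Hence $k/\kappa$ is close to a polynomial of one variable. The polynomial and the axis change with the point and the scale, but the polynomials stay in a compact family. We use this fact three times: to find one scale at which $u$ is close to an explicit solution, to improve that approximation at all smaller scales, and to gain derivatives.

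\subsection{Some Known Results}
Guan \cite{G} proved that a $C^{1,1}$ solution in the plane is smooth if $u_{x_2x_2}\ge c>0$ and $k\approx x_1^{2l}+Bx_2^{2m}$ with $l\le m$ and $B\ge0$. Guan and Sawyer \cite{GS} showed that, for right-hand sides of a similar form, a positive lower bound for $\Delta u$ is enough. Sawyer and Wheeden \cite{SW2} treated further classes of $k$ in the plane. Daskalopoulos and Savin \cite{DS} described the behavior at the origin of planar solutions with $k=|x|^\alpha$, and Jin and Xiong \cite{JX} studied planar solutions with $k=|x_2|^\alpha$.

For $n\ge3$, Rios, Sawyer and Wheeden \cite{RSW1} proved smoothness of $C^{2,1}$ solutions with $n-1$ nonvanishing principal curvatures for a class of $k$ that includes $k\approx|x|^{2m}$. In \cite{RSW2} they reached $C^2$ solutions when $k\approx|x|^{2m}$ is a sum of squares of smooth functions, with a further nondegeneracy condition if $m\ge2$. All finite type results known to us assume some structure of this kind. Degeneracies of infinite type, for which see \cite{SW2,KRSS}, are not considered here.

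Several of our tools have precedents. The partial Legendre transform is used as in \cite{G,RSW1}. Pogorelov's estimate in the directions along which $k$ is constant, and linearization to an operator of Grushin type, appear in \cite{DS,S2,LS}. Section \ref{Sflat} follows the perturbation methods of Caffarelli \cite{C1} and Savin \cite{S1}. Lemma \ref{slab} is a simple relative of the estimates of Caffarelli and Guti\'errez \cite{CG}. The use of the supremum of a second derivative in Proposition \ref{tangent} is familiar from the Evans--Krylov theorem.

\section{Technical Background and Hypotheses}

\subsection{Alexandrov Solutions}
A convex function $u$ is a \emph{solution} of \eqref{MA} if its Monge--Amp\`ere measure $|\partial u(\cdot)|$ equals $k(x,u,Du)\,dx$. For $u\in C^{1,1}$ this means that \eqref{MA} holds almost everywhere. We call $u$ \emph{strictly convex at $x_0$} if some supporting plane at $x_0$ meets the graph only there. The letters $c,C$ denote positive constants that may change from line to line.

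We use the following standard facts; see \cite{F,Gu,C1,C2}. In them, $S$ is a bounded open convex set.

\begin{itemize}
\item[(F1)] Monge--Amp\`ere measures converge weakly under locally uniform convergence. The Dirichlet problem in $S$ with bounded nonnegative density and constant boundary values has a unique solution. Two solutions with densities $f_1,f_2$ and equal boundary values differ by at most $C\|f_1-f_2\|_\infty^{1/n}$, where $C$ depends on $n$ and the diameter of $S$.

\item[(F2)] If $\det D^2u\ge\lambda>0$ and $0\le u\le h$ in $S$, then $\lambda|S|^2\le C_nh^n$. If $n=2$, then $\det D^2u\ge\lambda>0$ implies that $u$ is strictly convex.

\item[(F3)] Suppose that $u$ is constant on $\partial S$ and that its measure $\mu\neq0$ is \emph{doubling}: $\mu(E)\le C\mu(\frac12E)$ for all convex $E\subset S$, with dilation about the center of mass. Then $u$ is strictly convex and $C^1$ in $S$. Moreover, if $\ell$ is the tangent affine function at $x_0$ and $\Sigma=\{u-\ell<h\}\Subset S$, then $\Sigma-x_0\subset-C'(\Sigma-x_0)$, with $C'$ depending on $n$ and $C$. Nonnegative polynomial densities are doubling.

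\item[(F4)] The solution of the Dirichlet problem in (F1) is smooth in $S$ if the density is smooth and positive on $\overline S$. If $v_j\to v$ locally uniformly, $v$ is strictly convex, and the densities converge in $C^\infty_{\rm loc}$ to a positive function, then $v_j\to v$ in $C^\infty_{\rm loc}$. A solution of \eqref{MA} that is differentiable and strictly convex at $x_0$ is smooth near $x_0$ if $k(x_0,u(x_0),Du(x_0))>0$.
\end{itemize}

We write $\sigma_{n-1}(D^2u)=\tr\cof D^2u$. Applying (F1) to $u+s|x|^2/2$ and comparing the coefficients of $s$ shows that $\sigma_{n-1}(D^2u)\,dx$ is also weakly continuous along locally uniformly convergent sequences of smooth convex functions with smooth limit.

We will also use Glaeser's inequality \cite{Gl}: the square root of a nonnegative $C^2$ function on an open set is locally Lipschitz.

\subsection{Polynomials and Rescalings}
Put $d=n-1$ and $x=(x',t)\in\R^d\times\R$. Primes on $D$ and $\Delta$ indicate derivatives in $x'$, and $Q_r=\{|x'|<r,\ |t|<r\}$. For a function $f(t)$ set
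\[
\Phi_f(t)=\int_0^t(t-s)f(s)\,ds,\qquad q_f(x)=\tfrac12|x'|^2+\Phi_f(t),
\]
so that $\det D^2q_f=f(t)$.

Given an integer $M\ge1$, let $\PP$ be the compact set of polynomials $P(t)$ of degree at most $M$ such that $P\ge0$ on $[-1,1]$ and $\frac14\le\max_{[-1,1]}P\le4$. For $P\in\PP$, $0<\theta\le1$ and $\eta>0$,
\begin{equation}\label{poly}
\max_{|t|\le\theta}P\ge c\theta^M,\qquad |\{|t|\le1:P(t)<\eta\}|\le C\eta^{1/M},\qquad q_P\ge c|x|^{M+2}\ \text{ in }B_1,
\end{equation}
with constants depending only on $M$. By divided differences, a smooth function $\gamma$ on an interval $I$ of length $r$ satisfies
\begin{equation}\label{divdiff}
\max_I|\gamma|\ge c_m\,r^m\min_I|\gamma^{(m)}|.
\end{equation}

Let $u$ solve $\det D^2u=K(x,u,Du)$. We abbreviate $\zeta=(x',z,p)$ and write $K(x,z,p)=K(t,\zeta)$. A \emph{rescaling} of the pair $(u,K)$ is a pair
\begin{equation}\label{resc}
\tilde u(x)=\frac{(u-\ell)(Tx)}{h},\qquad
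\tilde K(x,z,p)=\frac{(\det T)^2}{h^n}\,K\big(Tx,\ hz+\ell(Tx),\ hT^{-\top}p+D\ell\big),
\end{equation}
where $h>0$, $\ell$ is affine, and $T$ is an invertible linear map of the form
\begin{equation}\label{T}
T(x',t)=(Ex'+tb,\ rt),\qquad r>0 .
\end{equation}
Then $\det D^2\tilde u=\tilde K(x,\tilde u,D\tilde u)$. The argument of $K$ in \eqref{resc} is an affine function of $(t,\zeta)$ whose $t$-component is $rt$.

By John's lemma, followed by a rotation, each bounded open convex set $S\ni0$ is \emph{normalized} by a map of the form \eqref{T}. This means that $B_1(a)\subset T^{-1}S\subset B_n(a)\subset B_{2n}$ for some point $a$.

Let $\DD_R=\{|t|\le R,\ |\zeta|\le R\}$. For smooth $K\ge0$ define
\[
[K]_R=\sup_{\DD_R}|D^{M+1}K|+\sup_{(t,\zeta)\ne(t,\zeta')\in\DD_R}\frac{|\sqrt{K(t,\zeta)}-\sqrt{K(t,\zeta')}|}{|\zeta-\zeta'|}.
\]
We write $K_j\Rightarrow P$ if $K_j$ converges locally uniformly to a polynomial $P(t)$ and $[K_j]_R\to0$ for every $R$. By interpolation the convergence then holds in $C^{M+1}_{\rm loc}$. This type of convergence is preserved by any fixed rescaling. It is also preserved by multiplication with functions that converge in $C^\infty_{\rm loc}$ to a positive constant.

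\subsection{Null Directions and Needles}

\begin{defn}
Let $u$ be convex and differentiable at $x_0$. Let $\ell$ be its tangent affine function there, and put $S_h=\{u-\ell<h\}$.
\begin{enumerate}
\item A unit vector $e$ is a \emph{null direction} at $x_0$ if there are points $x_j\to x_0$ such that $(x_j-x_0)/|x_j-x_0|\to e$ and $(u-\ell)(x_j)/|x_j-x_0|^2\to0$.
\item The function $k$ has \emph{finite type in the direction $e$} if \eqref{ft} has a nonzero derivative of some order $m\ge0$ at $s=0$.
\item The section $S_h$ is a \emph{$C_*$-needle} if it lies within distance $C_*\sqrt h$ of some line through $x_0$. The line may depend on $h$.
\end{enumerate}
\end{defn}

If $u$ is $C^2$, the null directions are the unit vectors in the kernel of $D^2u(x_0)$.

\section{Smoothness of Solutions}

\subsection{Standing Assumptions}
Throughout, $k\in C^\infty(\Omega\times\R\times\R^n)$ is nonnegative, $u$ is a convex solution of \eqref{MA} in $\Omega$, and $x_0\in\Omega$. We call $k$ \emph{factored} if $k=k_0(x)g(x,z,p)$ with $k_0\ge0$ and $g>0$ smooth. The equation of prescribed Gauss curvature $k_0(x)$ is of this form.

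\subsection{Main Results}
The first proposition produces second derivatives from information at a single point.

\begin{pro}\label{P1}
Let $u$ be differentiable and strictly convex at $x_0$. Assume that
\begin{itemize}
\item[i)] $k$ has finite type in every null direction at $x_0$;
\item[ii)] for some $C_*$, the section $S_h$ is a $C_*$-needle for all small $h$ (if $n=2$, for a sequence $h\to0$);
\item[iii)] either $k$ is factored, or $u-\ell\le C|x-x_0|^2$ near $x_0$.
\end{itemize}
Then $u\in C^{2,\alpha}$ near $x_0$ for some $\alpha>0$, and $D^2u(x_0)$ has rank at least $n-1$.
\end{pro}

\begin{pro}\label{P2}
Let $u\in C^{2,\alpha}$ near $x_0$ for some $\alpha\in(0,1)$. Suppose that $D^2u(x_0)$ has rank $n-1$ and that $k$ has finite type in the direction of its kernel. Then $u\in C^\infty$ near $x_0$.
\end{pro}

These are proved in \S\ref{SP1} and \S\ref{SP2}. Together with (F4), which covers the case of rank $n$, they give our basic theorem.

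\begin{thm}\label{Tmain}
Under the hypotheses of Proposition \ref{P1}, $u$ is $C^\infty$ in a neighborhood of $x_0$.
\end{thm}

\subsection{Some Consequences}\label{Scons}
The proofs of the following results are in \S\ref{Sproofs}.

\begin{thm}[$C^{1,1}$ solutions]\label{T11}
Suppose that $u\in C^{1,1}$ and $\sigma_{n-1}(D^2u)\ge c>0$ almost everywhere near $x_0$. If $k$ has finite type in every null direction at $x_0$, then $u$ is $C^\infty$ near $x_0$.
\end{thm}

\begin{thm}[Alexandrov solutions]\label{Tweak}
Let $k$ be factored, and suppose that $k_0$ does not vanish to infinite order at $x_0$ along any line. If $u$ is strictly convex at $x_0$, then $u$ is differentiable there. If, in addition, $u-\ell\ge c|x-x_0|^2$ near $x_0$ on some hyperplane through $x_0$, then $u$ is $C^\infty$ near $x_0$.
\end{thm}

\begin{thm}[The planar alternative]\label{Tplane}
Let $n=2$ and let $k$ be as in Theorem \ref{Tweak}. Then every solution is differentiable at $x_0$, and either it is $C^\infty$ near $x_0$, or $u-\ell=o(|x-x_0|^2)$ as $x\to x_0$.
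\end{thm}

\begin{cor}\label{Gauss}
Let $\Sigma\subset\R^{n+1}$ be a convex $C^{1,1}$ hypersurface with unit normal $\nu$ and Gauss curvature $\mathcal K(X,\nu(X))$, where $\mathcal K\ge0$ is smooth. Suppose that $n-1$ principal curvatures are bounded away from zero near $X_0$. If $\mathcal K(\cdot,\nu(X_0))$ does not vanish to infinite order at $X_0$ along any tangent line, then $\Sigma$ is smooth near $X_0$.
\end{cor}

\begin{rem}
(1) The curvature condition in Theorem \ref{T11} cannot be omitted: a multiple of $|x|^{2+2/n}$ is a nonsmooth $C^2$ solution for $k=|x|^2$. In fact, the condition is necessary for smoothness whenever $k\ge c|x-x_0|^2$, as was noted in \cite{RSW1}. Indeed, if $u$ is smooth, then $u_{ee}=O(|x-x_0|^2)$ for each $e\in\ker D^2u(x_0)$. A kernel of dimension at least two would give $\det D^2u=O(|x-x_0|^4)$.

(2) The type condition cannot be omitted, even for a polynomial $k$. Let $f_\pm$ solve $2ff''-4(f')^2=1$ with $f_\pm'(0)=0$, $f_+(0)=1$ and $f_-(0)=2$. Define
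\[
u=x_1^2f_\pm(x_2)+\tfrac12\sum_{i\ge3}x_i^2\qquad\text{for }\pm x_1\ge0 .
\]
Near the origin $u$ is convex and $C^{1,1}$, with $\det D^2u=x_1^2$ and $\sigma_{n-1}(D^2u)\ge c$. It is not $C^2$.

(3) Pogorelov's singular solutions with $k=1$ show that strict convexity is needed in Theorem \ref{Tweak} when $n\ge3$.
\end{rem}

\section{Some Estimates for the Model Equation}

In this section we study $\det D^2v=P(t)$ and its linearization at $q_P$, which is
\begin{equation}\label{Gr}
\phi_{tt}+P(t)\Delta'\phi=0 .
\end{equation}
The first two lemmas are known. Their short proofs are given in the Appendix, since we need the stated dependence of the constants.

\begin{lem}\label{grushin}
Let $P\in\PP$ and $0<r\le1$. A bounded distributional solution of \eqref{Gr} in $Q_r$ is smooth in $Q_{r/2}$, and $\|\phi\|_{C^m(Q_{r/2})}\le C(n,M,m,r)\|\phi\|_{L^\infty(Q_r)}$ for every $m$.
\end{lem}

\begin{lem}[Pogorelov]\label{pog}
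Let $v$ be smooth and convex with $\det D^2v=f(t)>0$, and let $\{v<h\}$ be compactly contained in the domain of $v$. If $\xi\in\R^d\times\{0\}$ is a unit vector, then $(h-v)v_{\xi\xi}\le C$ in $\{v<h\}$. The constant depends only on $n$ and on the supremum of $|v_\xi|$ over that set.
\end{lem}

The next two lemmas concern the following situation:

\begin{itemize}
\item[(S)] $U$ is open and convex. The functions $v_j$ are smooth convex solutions of $\det D^2v_j=P_j(t)>0$, on domains that eventually contain each compact subset of $U$. The polynomials $P_j$ have degree at most $M$ and converge to $P\not\equiv0$. Finally, $v_j\to v$ locally uniformly in $U$, and $v$ is strictly convex.
\end{itemize}

Write $L_j=v_j^{ab}\partial_{ab}$, where $(v_j^{ab})=(D^2v_j)^{-1}$. The set $U^+=U\cap\{P>0\}$ is $U$ with finitely many parallel hyperplanes removed. By (F4), $v_j\to v$ in $C^\infty_{\rm loc}(U^+)$. We must pass information across the hyperplanes without any bound for $D^2v_j$ near them.

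\begin{lem}\label{slab}
Assume (S), and let $B_s(x_1)\Subset U$, where $x_1=(x_1',t_1)$. There is a constant $C$ such that the following holds for all large $j$ and all $\eta>0$. Put $W=B_s(x_1)\cap\{|t-t_1|<\eta\}$. If $\phi\in C^2(\overline W)$ satisfies $L_j\phi\ge0$ and $\phi\le1$ in $W$, and $\phi\le0$ on the flat faces of $W$, then $\phi\le C\eta^{1/n}$ in $W\cap B_{s/2}(x_1)$.
\end{lem}

\begin{proof}
Let $x\in W\cap B_{s/2}(x_1)$ and let $\ell$ be the tangent affine function of $v_j$ at $x$. By the strict convexity of $v$ and compactness, $v_j-\ell\ge c_0$ on $\partial B_s(x_1)$, where $c_0>0$ is independent of $x$ and of large $j$. The function $\chi=\phi-(v_j-\ell)/c_0$ is nonpositive on $\partial W$, and $L_j\chi\ge-n/c_0$. The coefficient matrix of $L_j$ has determinant $1/P_j$. Hence the Alexandrov--Bakelman--Pucci estimate \cite[Theorem 9.1]{GT} gives
\[
\phi(x)=\chi(x)\le C\Big(\int_WP_j\,dx\Big)^{1/n}\le C\eta^{1/n}.\qedhere
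\]
\end{proof}

\begin{lem}\label{cross}
Assume (S). Let $\psi_j\ge0$ be smooth with $L_j\psi_j\le0$, and suppose that $\psi_j\to\psi$ in $C^2_{\rm loc}(U^+)$. If $\inf_F\psi_j\to0$ for some compact $F\subset U$, then $\psi\equiv0$.
\end{lem}

\begin{proof}
By the strong maximum principle, on each component of $U^+$ either $\psi\equiv0$ or $\psi>0$. Let $x_1\in U$ with $P(t_1)=0$, and suppose that $\psi>0$ on a component adjacent to $x_1$, say the one on which $t>t_1$. Fix $s$, and then $\eta$, so small that $C\eta^{1/n}\le\frac18$ in Lemma \ref{slab} and the upper face of $W$ lies in that component. For large $j$ we have $\psi_j\ge c_1>0$ on this face. Apply Lemma \ref{slab} to
\[
\phi=\frac{t-t_1+\eta}{2\eta}-\frac{\psi_j}{c_1}.
\]
It follows that $\psi_j\ge c_1/8$ in $B_{s/2}(x_1)\cap\{|t-t_1|<\eta/2\}$. In particular, $\psi>0$ on the next component. Thus, if $\psi\not\equiv0$, the functions $\psi_j$ are eventually bounded away from zero near each point of $U$. This contradicts the hypothesis on $F$.
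\end{proof}

\begin{lem}\label{linear}
Let $P_j\in\PP$ be positive on $[-1,1]$, with $P_j\to P$, and let $0<r\le1$. Let $v_j$ be smooth convex solutions of $\det D^2v_j=P_j$ in $Q_r$. Suppose that $\e_j\to0$ and that $\phi_j=(v_j-q_{P_j})/\e_j$ satisfies $|\phi_j|\le2$. Then a subsequence of $\phi_j$ converges locally uniformly in $Q_{r/2}$ to a solution $\phi$ of \eqref{Gr} with $\|\phi\|_{C^3(Q_{r/2})}\le C(n,M,r)$.
\end{lem}

\begin{proof}
Both $v_j$ and $q_j=q_{P_j}$ satisfy (S), with $U=Q_r$ and limit $q_P$. The matrices
\[
G_j=\int_0^1\cof\big((1-s)D^2q_j+sD^2v_j\big)\,ds
\]
are nonnegative and divergence free, and $G_j:D^2\phi_j=0$. In $U^+$ they converge smoothly to $\diag(PI_d,1)$. By Schauder estimates, a subsequence of $\phi_j$ converges in $C^2_{\rm loc}(U^+)$ to a function $\phi$ with $|\phi|\le2$.

For $\varphi\in C_0^\infty(Q_r)$ we have $\int\phi_j\,G_j:D^2\varphi=0$. Also $\tr G_j\le\sigma_{n-1}(D^2(q_j+v_j))$, and the right side converges weakly to a bounded function. So slabs of width $\eta$ about the zeros of $P$ contribute $O(\eta)$ to the integral as $j\to\infty$. Therefore $\phi$ solves \eqref{Gr} in $Q_r$ in the sense of distributions, and Lemma \ref{grushin} applies.

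It remains to prove uniform convergence near a point $x_1\in Q_{r/2}$ with $P(t_1)=0$. The concavity of $\log\det$ gives
\[
q_j^{ab}\partial_{ab}\phi_j\ge0,\qquad v_j^{ab}\partial_{ab}\phi_j\le0 .
\]
Given $\omega>0$, choose $s$ so that $|\phi-\phi(x_1)|<\omega$ on $\overline{B_s(x_1)}$ and this ball meets no other zero hyperplane of $P$. For fixed $\eta$ and large $j$, we have $|\phi_j-\phi(x_1)|\le2\omega$ at the points of the ball where $|t-t_1|\ge\eta$. Apply Lemma \ref{slab} to $\frac14(\phi_j-\phi(x_1)-2\omega)$ with the sequence $q_j$, and to $\frac14(\phi(x_1)-\phi_j-2\omega)$ with the sequence $v_j$. We obtain $|\phi_j-\phi(x_1)|\le2\omega+C\eta^{1/n}$ in $B_{s/2}(x_1)$. Since $C$ is independent of $\eta$, the proof is complete.
\end{proof}

The next lemma shows how the model equation arises as a limit.

\begin{lem}\label{compact}
Let $S_j$ be open convex sets with $B_{1/C_0}(a_j)\subset S_j\subset B_{C_0}$. Let $u_j\in C(\overline{S_j})$ be convex solutions of $\det D^2u_j=K_j(x,u_j,Du_j)$ with $u_j=1$ on $\partial S_j$ and $\min u_j=u_j(0)=0$.
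\begin{itemize}
\item[a)] The supremum of $K_j$ over $\{|x|\le C_0,\ |z|\le1,\ |p|\le1\}$ is at least $c(n,C_0)>0$.
\item[b)] Suppose that $K_j/\lambda_j\to P(t)$ locally uniformly, where $\lambda_j>0$ and $P\not\equiv0$ is a polynomial. Then, along a subsequence, $\lambda_j\to\lambda\in(0,\infty)$, the sets $S_j$ converge to an open convex set $S\ni0$, and $u_j\to v$ locally uniformly in $S$. The limit is strictly convex and $C^1$, and
\[
\det D^2v=\lambda P(t)\ \text{ in }S,\qquad v=1\ \text{ on }\partial S .
\]
For $0<\theta<1$, the sets $\{u_j<\theta\}$ converge to $\{v<\theta\}$ in the Hausdorff distance.
\end{itemize}
\end{lem}

\begin{proof}
Let $x\in S_j$, $m=1-u_j(x)$ and $\delta=\dist(x,\partial S_j)$. Compare $u_j$ with the cone that has vertex $(x,u_j(x))$ and equals $1$ on $\partial S_j$. As in the proof of Alexandrov's maximum principle, $\partial u_j(S_j)$ contains the convex hull of $B_{m/(2C_0)}$ and a point of norm $m/\delta$. Counting only the slopes of norm at most $L$, where $L\ge1$, gives
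\begin{equation}\label{alex}
m^{n-1}\min\{m/\delta,L\}\le C\sup\{K_j:|x|\le C_0,\ |z|\le1,\ |p|\le L\}.
\end{equation}
Taking $x=0$ and $L=1$ proves a), and so $\lambda_j\ge c$ in b).

On $B_{1/(2C_0)}(a_j)$ we have $|Du_j|\le2C_0$. The Monge--Amp\`ere mass of this ball is therefore bounded, which gives $\lambda_j\le C$. For each $L$ and all large $j$, \eqref{alex} now yields $m\le C(\delta^{1/n}+L^{-1/(n-1)})$, with $C$ independent of $L$. Hence any limit $v$ equals $1$ on $\partial S$, the origin lies in $S$, and the sets $\{u_j<\theta\}$ stay away from $\partial S$. The remaining assertions follow from (F1) and (F3).
\end{proof}

\begin{pro}\label{tangent}
Let $P\ge0$ be a nonzero polynomial of degree at most $M$. Let $v$ solve $\det D^2v=P(t)$ in a bounded open convex set $S\ni0$, with $v=1$ on $\partial S$ and $\min v=v(0)=0$. Put $V_\theta=\{v<\theta\}$ and $\tau(\theta)=\sup_{V_\theta}|t|$. If $n\ge3$, assume that
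\begin{equation}\label{vol}
|V_\theta|\le C\,\tau(\theta)\,\theta^{d/2}\qquad\text{for all small }\theta .
\end{equation}
Then there are an even integer $m\in[0,M]$ and rescalings $(v_i,P_i)$ of $(v,P)$ such that $P_i\to t^m$ and $v_i\to q_{t^m}$ uniformly on $B_2$.
\end{pro}

\begin{proof}
By (F3), $v$ is strictly convex and $C^1$. Let $v^\delta$ solve $\det D^2v^\delta=P+\delta$ in $S$ with the same boundary values. These functions are smooth, and $v^\delta\to v$ uniformly as $\delta\to0$. By Lemma \ref{pog}, $D'^2v^\delta\le CI$ in $V_{1/2}$ for small $\delta$. In particular,
\begin{equation}\label{upper}
v(x',0)\le C|x'|^2\qquad\text{near }0 .
\end{equation}

\emph{Step 1. If $n=2$, then \eqref{vol} holds.} Since $v$ is strictly convex, the partial Legendre transforms $w^\delta(y,t)=\sup_{x_1}(x_1y-v^\delta(x_1,t))$ are smooth and uniformly bounded in a fixed neighborhood of the origin. There they satisfy $w^\delta_{tt}+(P+\delta)w^\delta_{yy}=0$ and $w^\delta_{yy}=1/v^\delta_{11}$. After a dilation of $y$, Lemma \ref{grushin} bounds $w^\delta_{yy}$. Thus $v^\delta_{11}\ge c$ in a fixed neighborhood of the origin. For small $\theta$, each slice $V_\theta\cap\{t={\rm const}\}$ therefore has length at most $C\sqrt\theta$, and \eqref{vol} follows.

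\emph{Step 2. Blow-up.} Let a map \eqref{T} normalize $V_\theta$. Then $\tau(\theta)\le2nr$. By \eqref{upper}, $|E^{-1}|\le C\theta^{-1/2}$, and by \eqref{vol}, $|\det E|\le C\theta^{d/2}$. Hence $|E|\le C\theta^{1/2}$. We may therefore replace $E$ by $\theta^{1/2}I$, and $T^{-1}V_\theta$ still lies between two balls of comparable radii.

Take $\theta_i\to0$, and let $T_i$ be the corresponding maps. The densities of $v(T_ix)/\theta_i$ are multiples of $P(r_it)$, and $r_i\to0$. Let $m$ be the order of vanishing of $P$ at $0$. By Lemma \ref{compact}, a subsequence of these functions converges in a convex set $U\ni0$ to a strictly convex $C^1$ solution $v_\infty$ of $\det D^2v_\infty=c\,t^m$.

\emph{Step 3. The matrix $D'^2v_\infty$ is constant in $U\cap\{t\ne0\}$.} Fix a unit vector $\xi\in\R^d\times\{0\}$ and put
\[
\mu(\theta)=\limsup_{\delta\to0}\ \sup_{V_\theta}v^\delta_{\xi\xi}.
\]
This function is nondecreasing, and it is bounded for $\theta\le\frac12$. Choose $\delta_i$ so small that $v^{\delta_i}(T_ix)/\theta_i$ satisfies (S) with limit $v_\infty$, and so that
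\[
\sup_{V_{\theta_i}}v^{\delta_i}_{\xi\xi}\le\mu(\theta_i)+\tfrac1i,\qquad
\sup_{V_{\theta_i/2}}v^{\delta_i}_{\xi\xi}\ge\mu(\theta_i/2)-\tfrac1i .
\]
The function $\psi_i=\mu(\theta_i)+\frac1i-v^{\delta_i}_{\xi\xi}\circ T_i$ is nonnegative on $T_i^{-1}V_{\theta_i}$. Differentiating the equation twice in the direction $\xi$ shows that $L_i\psi_i\le0$. The infimum of $\psi_i$ over $T_i^{-1}V_{\theta_i/2}$ tends to zero, and these sets lie in a compact subset of $U$ for large $i$. Lemma \ref{cross} gives $\partial_{\xi\xi}v_\infty=\mu(0+)$ in $U\cap\{t\neq0\}$. The limit $v_\infty$ does not depend on $\xi$, so the claim follows.

\emph{Step 4.} Near the origin we now have $v_\infty=\frac12Ax'\cdot x'+\beta(t)\cdot x'+\gamma(t)$, with $A$ positive definite. For $t\ne0$ the equation reads
\[
\det A\,\big(\beta''\cdot x'+\gamma''-A^{-1}\beta'\cdot\beta'\big)=c\,t^m ,
\]
so $\beta''=0$ there. Since $v_\infty$ is $C^1$ and vanishes with its gradient at $0$, we conclude that
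\[
v_\infty=\tfrac12A(x'+tb)\cdot(x'+tb)+c'\,t^{m+2}
\]
near $0$, for some $b\in\R^d$ and $c'>0$. One further fixed rescaling turns this function into $q_{t^m}$ on $B_3$.
\end{proof}

\section{Improvement of Flatness}\label{Sflat}

In this section, constants depend only on $n$ and $M$. For smooth $K\ge0$ we write $K^0(t)=K(t,0)$.

\begin{defn}
The pair $(u,K)$ is \emph{$\e$-flat} if $u$ is a convex solution of $\det D^2u=K(x,u,Du)$ in a neighborhood of $\overline{B_1}$, and
\[
\tfrac12<\max_{|t|\le1}K^0<2,\qquad[K]_1<\e^{2n},\qquad\max_{\overline{B_1}}|u-q_{K^0}|<\e .
\]
\end{defn}

\begin{lem}\label{improve}
There are $\theta,\e_0\in(0,\frac14)$ with the following property. Let $(u,K)$ be $\e$-flat with $\e\le\e_0$. Then there are a number $\rho\in[c\theta^{1+M/2},2\theta]$, a symmetric matrix $A$, a vector $b$ and an affine function $\ell$, with
\[
|A-I|+|b|+|\ell(0)|+|D\ell|\le C\e,
\]
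such that the rescaling \eqref{resc} with
\[
h=\rho^2,\qquad T(x',t)=(\rho A^{-1/2}x'-\theta t\,b,\ \theta t)
\]
is $\e/2$-flat. The associated affine map of the variables $(t,\zeta)$ sends $\DD_1$ into $\DD_1$.
\end{lem}

\begin{proof}
The number $\theta$ will be fixed below in terms of $n$ and $M$. Suppose that the conclusion fails for $\e_j$-flat pairs $(u_j,K_j)$ with $\e_j\to0$.

\emph{Step 1. Linearization.} Adding $C\e_j^{2n}$ to the Taylor polynomial of $K_j^0$ gives $P_j\in\PP$, positive on $[-1,1]$, with
\begin{equation}\label{KP}
|K_j(t,\zeta)-P_j(t)|\le C\e_j^{2n}\qquad\text{on }\DD_1 .
\end{equation}
We may assume that $P_j\to P$. By \eqref{poly} there are $h_0,r_1>0$ such that, for large $j$, the set $S_j=\{x\in B_1:u_j<h_0\}$ satisfies $Q_{r_1}\subset S_j\subset B_{1/2}$, and $|(x',u_j,Du_j)|\le1$ almost everywhere in $S_j$.

Let $v_j$ solve $\det D^2v_j=P_j$ in $S_j$ with $v_j=h_0$ on $\partial S_j$. By (F1) and \eqref{KP}, $|u_j-v_j|\le C\e_j^2$. Lemma \ref{linear} now shows that, along a subsequence,
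\begin{equation}\label{conv}
(u_j-q_{P_j})/\e_j\to\phi\qquad\text{locally uniformly in }Q_{r_1/2},
\end{equation}
where $\phi$ solves \eqref{Gr} and $\|\phi\|_{C^3}\le C$.

\emph{Step 2. Expansion of $\phi$.} Put $\kappa=\max_{|t|\le\theta}P$ and $\rho=\theta\sqrt\kappa$. By \eqref{poly}, $\rho$ lies in the required range. Let $\ell$ be the first order Taylor polynomial of $\phi$ at $0$, and set $b=D'\phi_t(0)$, $B=D'^2\phi(0)$ and
\[
\phi^\flat=\ell+t\,b\cdot x'+\tfrac12Bx'\cdot x'-(\tr B)\,\Phi_P(t).
\]
The difference $\psi=\phi-\phi^\flat$ satisfies
\[
\psi(x',0)=O(|x'|^3),\qquad\psi_t(x',0)=O(|x'|^2),\qquad\psi_{tt}=-P\,(\Delta'\phi-\tr B)=O(P|x|).
\]
Hence, on $R=\{|t|\le\theta,\ |x'|\le2\rho\}$,
\begin{equation}\label{exp}
|\phi-\phi^\flat|\le C(\rho^3+\theta\rho^2+\theta^3\kappa)\le C_1\theta\rho^2 .
\end{equation}
Here $\theta$ is taken small enough that $R\Subset Q_{r_1/2}$.

\emph{Step 3. The new pair.} Take $A_j=I+\e_jB$, $b_j=\e_jb$ and $\ell_j=\e_j\ell$. Then
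\[
\ell_j+\tfrac12A_j(x'+tb_j)\cdot(x'+tb_j)+\frac{\Phi_{P_j}(t)}{\det A_j}=q_{P_j}+\e_j\phi^\flat+o(\e_j).
\]
Let $(\tilde u_j,\tilde K_j)$ be the corresponding rescaling. For large $j$, the map $T$ sends $\overline{B_1}$ into $R$.

The function $\tilde K_j$ is $(\kappa\det A_j)^{-1}K_j$ composed with an affine map of $(t,\zeta)$. The linear part of this map has norm at most $C\theta$, and its restriction to the $\zeta$ variables has norm at most $C\rho$. To check this, note that the old gradient, after subtraction of $D\ell_j$, has components $\rho A_j^{1/2}p'$ and $\rho^2p_n/\theta+\rho\,b_j\cdot A_j^{1/2}p'$. For small $\theta$ and large $j$, the map sends $\DD_1$ into $\DD_1$. Consequently
\[
[\tilde K_j]_1\le C\Big(\frac{\theta^{M+1}}\kappa+\frac\rho{\sqrt\kappa}\Big)[K_j]_1\le C_2\theta\,\e_j^{2n}.
\]
By \eqref{KP}, $\tilde K_j^0(t)=P_j(\theta t)/(\kappa\det A_j)+o(\e_j)$. So $\max_{|t|\le1}\tilde K_j^0\to1$, and \eqref{conv} and \eqref{exp} give
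\[
|\tilde u_j-q_{\tilde K_j^0}|\le\e_j\big(C_1\theta+o(1)\big)\qquad\text{on }\overline{B_1}.
\]
Fix $\theta$ so that also $C_1\theta\le\frac14$ and $C_2\theta<2^{-2n}$. Then the new pairs are $\e_j/2$-flat for large $j$, a contradiction.
\end{proof}

\begin{pro}\label{epsreg}
There are $\e_0,\alpha>0$ such that, if $(u,K)$ is $\e_0$-flat and $[K]_2<\e_0^{2n}$, then $u\in C^{2,\alpha}$ near the origin and $D'^2u(0)$ is positive definite.
\end{pro}

\begin{proof}
Iterate Lemma \ref{improve}, decreasing $\e_0$ if necessary. After $i$ steps we have an $\e_02^{-i}$-flat rescaling $(u_i,K_i)$ of $(u,K)$, given by an affine function $\ell_i$ and by
\[
h=\rho_i^2,\qquad T_i(x',t)=(\rho_iE_ix'-\theta^it\,b_i,\ \theta^it).
\]
The ratios $\rho_{i+1}/\rho_i$ lie in $[c\theta^{1+M/2},2\theta]$. Also
\[
|E_{i+1}-E_i|\le C\e_02^{-i}|E_i|,\qquad|b_{i+1}-b_i|\le C\e_02^{-i}\rho_i\theta^{-i}|E_i| .
\]
Thus $E_i$ converges and stays close to $I$. The function $K_i$ equals $\theta^{2i}\rho_i^{-2}(\det E_i)^2K$ composed with a map of $\DD_1$ into $\DD_1$. Since $\max K_i^0>\frac12$ and $K\le C$ on $\DD_1$, we get $\rho_i\le C\theta^i$. Hence $b_i$ is bounded and $T_i(B_1)\supset B_{c\rho_i}$.

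In the original variables, flatness says that on $B_{c\rho_i}$
\[
\Big|u-\ell_i-\tfrac12|E_i^{-1}(x'+tb_i)|^2-\Psi_i(t)\Big|\le\e_02^{-i}\rho_i^2,
\]
where
\[
\Psi_i''(t)=(\det E_i)^2K(t,\zeta_i(t)),\qquad\zeta_i(t)=\big(-tb_i,\ \ell_i(-tb_i,t),\ D\ell_i\big).
\]
For $|t|\le\theta^i$ we have $|\zeta_i|\le1$, so $|D\ell_i|\le1$ and $|\zeta_i'|\le C$. By interpolation, $|DK|\le C$ on $\DD_1$. Therefore $|\Psi_i'''|\le C$. It follows that on $B_{c\rho_i}$ the function $u$ differs from a quadratic polynomial by at most
\[
C(2^{-i}+\rho_i)\rho_i^2\le C\rho_i^{2+\alpha},
\]
for a suitable $\alpha\in(0,1)$.

All sufficiently small translates of $(u,K)$ in $x$ are also $\e_0$-flat. So the same estimate holds at every point near the origin, and Campanato's characterization gives $u\in C^{2,\alpha}$ there. Finally, $D'^2u(0)=\lim E_i^{-\top}E_i^{-1}$ is positive definite.
\end{proof}

\section{The Proof of Proposition \ref{P1}}\label{SP1}

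We may assume that $x_0=0$ and $\ell=0$, and that $k$ is defined for all $x\in\R^n$. By (F4) we may also assume that $k(0,0,0)=0$. Strict convexity at $0$ means that $R(h)=\sup_{S_h}|x|\to0$ as $h\to0$.

\emph{Step 1. Choice of heights.} If $n=2$, let $h_j\to0$ be the sequence in ii). If $n\ge3$, hypothesis ii) shows that
\[
N(h)=\frac{|S_h|}{R(h)\,h^{d/2}}
\]
is bounded for small $h$. We can therefore choose $h_j\to0$ with
\begin{equation}\label{select}
N(h)\le2N(h_j)\qquad\text{for all }h\le h_j .
\end{equation}
We pass to subsequences freely, and often omit the index $j$.

\emph{Step 2. Normalization.} Let $e_j$ be the direction of the axis of the needle $S_{h_j}$. For each $j$, rotate the coordinates so that $e_j$ is the $t$-direction, and let a map $T$ of the form \eqref{T} normalize $S_h$. Then $r\to0$ and
\begin{equation}\label{Eb}
|E|+|b|\le C\sqrt h,\qquad\Lambda:=h^{-n}(\det T)^2\le Cr^2/h .
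\end{equation}
Since $u$ is differentiable at $0$, the inclusion $T^{-1}S_h\subset B_{2n}$ gives $h|T^{-1}|\to0$. If $u\le C|x|^2$, it gives $h|T^{-1}|\le C\sqrt h$. The function $u_j=u(Tx)/h$ solves the equation with right-hand side
\[
K_j=\Lambda\hat k_j,\qquad\hat k_j(x,z,p)=k(Tx,hz,hT^{-\top}p).
\]
Now $\hat k_j\to0$ locally uniformly, so Lemma \ref{compact}\,a) implies that $\Lambda\to\infty$. By \eqref{Eb}, $h/r^2\to0$. The set $\overline{S_h}$ contains a point with $|t|\ge r$ and $|x'|\le C_*\sqrt h$. Therefore $e_j$ converges, up to sign, to a null direction $e$.

\emph{Step 3. The limit of the right-hand sides.} By i), $\partial_e^Mk(0,0,0)\ne0$ for some $M\ge1$, the derivative being taken in $x$. Assume first that $u\le C|x|^2$. Put
\[
\gamma_j(t)=k(rte_j,0,0),\qquad\kappa=\max_{|t|\le1}\gamma_j .
\]
By \eqref{divdiff}, $\kappa\ge cr^M$, while $|\gamma_j^{(M+1)}|\le Cr^{M+1}$ on bounded sets. So $\gamma_j/\kappa$ converges locally uniformly to a nonzero polynomial $P\ge0$ of degree at most $M$.

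On bounded sets, Glaeser's inequality and Step 2 show that $\sqrt{\hat k_j}$ is $C\sqrt h$-Lipschitz in $\zeta$, and that
\[
\big|\sqrt{\hat k_j}-\sqrt{\gamma_j}\big|\le C\sqrt h .
\]
Lemma \ref{compact}\,a) and \eqref{Eb} now give $c\le\Lambda(\kappa+h)\le\Lambda\kappa+Cr^2$. Thus $\Lambda\kappa\ge c/2$ for large $j$, and another use of \eqref{Eb} yields the key inequality
\[
h\le Cr^2\kappa .
\]
Also $|D^{M+1}\hat k_j|\le Cr^{M+1}\le Cr\kappa$ on bounded sets. Altogether, $\hat k_j/\kappa\Rightarrow P$.

If instead $k$ is factored, the same argument applies to $k_0$, for which no bound on $h|T^{-1}|$ is needed. The remaining factor $g(Tx,hz,hT^{-\top}p)$ converges in $C^\infty_{\rm loc}$ to $g(0,0,0)>0$.

In both cases Lemma \ref{compact}\,b) applies. After multiplying $P$ by a positive constant, we obtain
\[
K_j\Rightarrow P,\qquad u_j\to v,\qquad\det D^2v=P(t)\ \text{ in }S,\qquad v=1\ \text{ on }\partial S .
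\]

\emph{Step 4. The volume condition.} Let $n\ge3$ and fix $\theta\in(0,1]$. In the notation of Proposition \ref{tangent}, $T^{-1}S_{\theta h_j}\to V_\theta$, where $V_1=S$. Since $|E|+|b|=o(r)$, we have $R(\theta h_j)/r\to\tau(\theta)$. Therefore, by \eqref{select},
\[
\frac{|V_\theta|\,\tau(1)}{|S|\,\tau(\theta)\,\theta^{d/2}}=\lim_{j\to\infty}\frac{N(\theta h_j)}{N(h_j)}\le2 .
\]
This is \eqref{vol}.

\emph{Step 5. Conclusion.} Let $\e_0$ be as in Proposition \ref{epsreg}. By Proposition \ref{tangent}, some rescaling of $(v,P)$ is $\e_0/2$-flat, and its function is defined on $B_2$. Apply this fixed rescaling to $(u_j,K_j)$. For large $j$, the resulting pair satisfies the hypotheses of Proposition \ref{epsreg}. Hence $u\in C^{2,\alpha}$ near $0$, and $D^2u(0)$ is positive definite on a hyperplane. \qed

\section{The Proof of Proposition \ref{P2}}\label{SP2}

After an affine normalization, $x_0=0$, $u(0)=0$, $Du(0)=0$ and $D^2u(0)=\diag(I_d,0)$. The hypothesis says that $\partial_t^Mk(0,0,0)\ne0$ for some $M\ge1$.

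\emph{Step 1. The partial Legendre transform.} Near the origin, use $y=D'u$ and $t$ as coordinates, and put $w(y,t)=x'\cdot y-u$. Then $D_yw=x'$ and $w_t=-u_t$, so $w\in C^{2,\alpha}$. Define
\[
B=D_y^2w=(D'^2u)^{-1},\qquad Z=(D_yw,\ y\cdot D_yw-w,\ y,\ -w_t)=(x',u,Du).
\]
Since $w_{tt}=-\det D^2u/\det D'^2u$, the equation becomes
\begin{equation}\label{Leg}
w_{tt}+f\det B=0,\qquad f(y,t)=k\big(t,Z(y,t)\big).
\end{equation}
We have $B(0)=I$, $Z(0)=0$ and $Z_t(0)=0$. Choose $r_0$ so small that, on $Q_{3r_0}$, the matrix $\cof B$ is close to $I$ and $|Z|+|Z_t|$ is small. We can then also arrange that
\begin{equation}\label{lines}
\Big|\frac{d^M}{dt^M}k(t,\lambda(t))\Big|\ge c
\end{equation}
on $I$ whenever $\lambda$ is the linear interpolant of $Z(y_0,\cdot)$ between the endpoints of an interval $I$ with $\{y_0\}\times I\subset Q_{3r_0}$.

\emph{Step 2. Adapted boxes.} We claim that for $(y_0,t_0)\in Q_{r_0}$ and small $\rho$ there are a number $r$ and a polynomial $P\in\PP$, positive on $[-1,1]$, such that with $\kappa=\rho^2/r^2$,
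\begin{equation}\label{box}
c\rho\le r\le C\rho^{2/(M+2)},\qquad\Big|f(y,t)-\kappa P\Big(\frac{t-t_0}r\Big)\Big|\le Cr\kappa
\end{equation}
on $R=\{|y-y_0|\le\rho,\ |t-t_0|\le r\}$.

Consider first any $r\le r_0$ for which $\max_Rf\le\rho^2/r^2$. Then $|w_{tt}|\le C\rho^2/r^2$ on $R$, and also $|w_{tt}|\le C\rho/r$ because $f$ is bounded. Let $\hat w$ be affine in $t$ and equal to $w$ at $t=t_0\pm r$. On $R$ we have $|w-\hat w|\le C\rho^2$ and $|D_y^2(w-\hat w)|\le C$, and hence $|D_y(w-\hat w)|\le C\rho$. Moreover, $w_t(y_0,\cdot)$ has oscillation at most $C\rho$.

Thus $Z(y_0,\cdot)$ is within $C\rho$ of an affine function, and so within $C\rho$ of its linear interpolant $\lambda$. Since $Z$ is Lipschitz, $|Z-\lambda(t)|\le C\rho$ on $R$. Put $\gamma(t)=k(t,\lambda(t))$. By Glaeser's inequality, \eqref{lines} and \eqref{divdiff},
\begin{equation}\label{gam}
|\sqrt f-\sqrt\gamma|\le C\rho\ \text{ on }R,\qquad\max_{|t-t_0|\le r}\gamma\ge cr^M .
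\end{equation}
It follows that $r^M\le C\rho^2/r^2$.

For small $\rho$ this is impossible when $r=r_0$. By continuity, there is then an $r<r_0$ with $\max_Rf=\rho^2/r^2=\kappa$. For this $r$ we have $cr^M\le\kappa\le C$, which gives the bounds for $r$ in \eqref{box}. Also, \eqref{gam} gives $|f-\gamma|\le C\rho\sqrt\kappa=Cr\kappa$. The Taylor polynomial of $\gamma$ of degree $M$ at $t_0$ has error at most $Cr^{M+1}\le Cr\kappa$. Adding a constant of size $Cr\kappa$ makes it positive, and the claim follows.

\emph{Step 3. The equation for differences.} Let $s\ge2+\alpha$ be nonintegral. We say that $(H_s)$ holds if $w(\cdot,t)\in C^s$ and $w_t(\cdot,t)\in C^{s-1}$, with bounds that are locally uniform in $Q_{r_0}$. We know $(H_{2+\alpha})$. Assume $(H_s)$, so that $Z$ is $C^{s-1}$ and $B$ is $C^{s-2}$ in $y$. Put
\[
\beta=\frac\alpha{3(M+2)} .
\]
Fix an integer $m>s$, and let $\delta_a$ be the difference operator in $y$ with a small increment $a\in\R^d$. For $(y_0,t_0)$ in a compact subset of $Q_{r_0}$, take the box $R$ of Step 2 with $\rho=|a|^{1-\beta}$.

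Set $V=\delta_a^mw$ and $G=\cof B(y_0,t_0)$, and write $P$ for $P((t-t_0)/r)$. Then $|V|\le C|a|^s$. We claim that at points of $R$ with $|y-y_0|\le\rho/2$,
\begin{equation}\label{Veq}
|V_{tt}+\kappa P\,G:D_y^2V|\le C\big(\kappa r^\alpha|a|^{s-2}+\sqrt\kappa\,|a|^{s-1}+|a|^s\big).
\end{equation}

Fix such a point $(y,t)$. Let $Z^\flat$ and $B^\flat$ be the Taylor polynomials of $Z(\cdot,t)$ and $B(\cdot,t)$ at $y$, of degrees $\lfloor s-1\rfloor$ and $\lfloor s-2\rfloor$. At the points $y+ia$, $0\le i\le m$, we have
\[
|Z-Z^\flat|\le C|a|^{s-1},\qquad|B-B^\flat|\le C|a|^{s-2},
\]
and both $B$ and $B^\flat$ are within $Cr^\alpha$ of $B(y_0,t_0)$. Write
\[
f\det B=k(t,Z^\flat)\det B^\flat+\big(k(t,Z)-k(t,Z^\flat)\big)\det B^\flat+f\,(\det B-\det B^\flat).
\]
The first term is a smooth function of $y$ with bounded derivatives, so its $m$-th difference is $O(|a|^m)$. By Glaeser's inequality, the second term is bounded by
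\[
C|Z-Z^\flat|\big(\sqrt f+|Z-Z^\flat|\big)\le C\big(\sqrt\kappa\,|a|^{s-1}+|a|^s\big).
\]
By \eqref{box}, the third term equals $\kappa P\,G:(B-B^\flat)+O(\kappa r^\alpha|a|^{s-2})$. Since $\delta_a^m(B-B^\flat)=D_y^2V$, applying $\delta_a^m$ to \eqref{Leg} proves \eqref{Veq}.

\emph{Step 4. A gain of regularity.} The function $\tilde V(y,t)=V(y_0+\rho G^{1/2}y,\,t_0+rt)$ is $C^2$ and satisfies
\[
|\tilde V_{tt}+P\Delta_y\tilde V|\le\mathcal E:=C\big(r^\alpha\rho^2|a|^{s-2}+r\rho|a|^{s-1}+r^2|a|^s\big)\qquad\text{in }B_{1/4}.
\]
Because $P>0$, there is a solution $V_1$ of \eqref{Gr} in $B_{1/4}$ with the boundary values of $\tilde V$. The maximum principle gives $|V_1|\le C|a|^s$, and the barrier $\mathcal E(1-t^2)/2$ gives $|\tilde V-V_1|\le\mathcal E$. By Lemma \ref{grushin}, $|DV_1|\le C|a|^s$ near the origin. Therefore
\[
|\delta_a^{m+1}w(y_0,t_0)|\le C|a|^s\Big(\frac{|a|}\rho+r^\alpha\frac{\rho^2}{|a|^2}+r\frac\rho{|a|}+r^2\Big)\le C|a|^{s+\beta}.
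\]
In the last step we used $|a|/\rho=|a|^\beta$ and $r\le C|a|^{1/(M+2)}$.

Choose a nonintegral $s'\in[s+\beta/2,s+\beta]$. By the characterization of H\"older spaces through differences \cite{Tr}, $w(\cdot,t)\in C^{s'}$ locally uniformly. Since $Z$ is $C^{s-1}$ in $y$, equation \eqref{Leg} shows that $w_{tt}(\cdot,t)\in C^{s'-2}$. Interpolation on $t$-intervals of length $|a|$ gives
\[
|\delta_a^{m+1}w_t|\le C\Big(|a|^{-1}\sup|\delta_a^{m+1}w|+|a|\sup|\delta_a^{m+1}w_{tt}|\Big)\le C|a|^{s'-1}.
\]
Thus $(H_{s'})$ holds.

\emph{Step 5. Conclusion.} The gain $\beta$ does not depend on $s$, so all $y$-derivatives of $w$ and $w_t$ are locally bounded in $Q_{r_0}$. Repeated differentiation of \eqref{Leg} shows that $w\in C^\infty$. Inverting the transform gives $u\in C^\infty$ near $0$. \qed

\section{Proofs of Results in Subsection \ref{Scons}}\label{Sproofs}

In each proof we take $x_0=0$ and subtract a supporting affine function, so that $u\ge0$ and $u(0)=0$.

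\begin{proof}[Proof of Theorem \ref{T11}]
Hypotheses i) and iii) of Proposition \ref{P1} hold. We must check strict convexity and ii).

Suppose that $u$ vanishes on a segment issuing from $0$. Its direction is null, so $k(x,u,Du)>0$ at points of the segment arbitrarily close to $0$. Near such a point, $\det D^2u\ge\lambda>0$, while $u$ is at most a constant times the square of the distance to the segment. Cylinders of fixed length and radius $c\sqrt h$ about the segment have volume comparable to $h^{d/2}$. This contradicts (F2) for small $h$. Hence $u$ is strictly convex at $0$.

Let $a_1\le\dots\le a_n$ be the semiaxes of the John ellipsoid of $S_h$. Since $u\le C|x|^2$, we have $a_1\ge c\sqrt h$. Use coordinates along these axes, and let $\tilde u$ be $u/h$ transplanted from the ellipsoid to $B_1$ by the diagonal map. Then $|D\tilde u|\le2$ in $B_{1/2}$. By the area formula on coordinate slices, each principal minor of $D^2\tilde u$ of order $d$ has bounded integral over $B_{1/2}$. Averaging $\sigma_{n-1}(D^2u)\ge c$ over the half-size ellipsoid gives
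\[
c\le\frac{Ch^d}{(a_1\cdots a_d)^2}.
\]
Together with the lower bound for $a_1$, this yields $a_d\le C\sqrt h$. So $S_h$ is a $C_*$-needle with $C_*$ independent of $h$, and Theorem \ref{Tmain} applies.
\end{proof}

Corollary \ref{Gauss} follows by writing $\Sigma$ as a graph over its tangent plane at $X_0$.

\begin{proof}[Proof of Theorem \ref{Tweak}]
We first show that the Monge--Amp\`ere measure is doubling near $0$. By compactness of the unit sphere and \eqref{divdiff}, there are $M$ and $c$ such that $\max k_0\ge cr^M$ on every segment of length $r$ near $0$. On a convex set $E$ of small diameter $r$, the function $k_0$ differs from a polynomial of degree at most $M$ by $O(r^{M+1})=O(r)\sup_Ek_0$. John's lemma and the equivalence of norms on polynomials then give
\[
\int_Ek_0\le|E|\sup_Ek_0\le C\int_{\frac12E}k_0 .
\]
The factor $g(x,u,Du)$ is locally bounded above and below, so the claim follows. By (F3), $u$ is $C^1$ near $0$ and
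\begin{equation}\label{bal}
S_h\subset-CS_h\qquad\text{for small }h .
\end{equation}

Now suppose that $u\ge c|x|^2$ near $0$ on a hyperplane $H\ni0$. Let $\bar x\in\overline{S_h}$ be a point farthest from $H$. Each $x\in S_h$ can be written as $x=s\bar x+z$ with $|s|\le1$ and $z\in H$. By \eqref{bal} and convexity, $z\in C'\overline{S_h}$, and so $|z|\le C\sqrt h$. Hence $S_h$ is a $C_*$-needle with $C_*$ independent of $h$, and Theorem \ref{Tmain} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tplane}]
Every segment issuing from $0$ contains points where $k_0>0$. Near those points $u$ is strictly convex, by (F2). Thus $u$ is strictly convex at $0$. As in the preceding proof, $u$ is differentiable at $0$ and \eqref{bal} holds.

If $u$ is not $o(|x|^2)$, there are points $x_j\to0$ with $h_j:=u(x_j)\ge c|x_j|^2>0$. Since $x_j\notin S_{h_j}$, there is a unit vector $\nu_j$ such that $x\cdot\nu_j\le|x_j|\le C\sqrt{h_j}$ on $S_{h_j}$. By \eqref{bal}, $|x\cdot\nu_j|\le C\sqrt{h_j}$ there. So the sections $S_{h_j}$ are $C_*$-needles with a common $C_*$, and Theorem \ref{Tmain} applies.
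\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{grushin}]
After mollification in $x'$, the equation shows that $\phi$ is smooth. It therefore suffices to prove the estimate for smooth solutions in a slightly smaller cylinder. Let $r/2\le s<s'\le3r/4$. Every smooth solution $f$ satisfies the Caccioppoli inequality
\[
\int_{Q_s}\big(f_t^2+P|D'f|^2\big)\le\frac C{(s'-s)^2}\int_{Q_{s'}}f^2 .
\]
By \eqref{poly} and the one-dimensional Sobolev inequality, every smooth function $g(t)$ satisfies
\[
\int_{-s}^sg^2\le\frac1\eta\int_{-s}^sPg^2+C\eta^{1/M}\int_{-s}^s(g^2+g_t^2).
\]
Apply this to the components of $D'\phi$, which also solve \eqref{Gr}. With $F(s)=\int_{Q_s}|D'\phi|^2$, we obtain
\[
F(s)\le\frac C{(s'-s)^2}\Big(\frac1\eta\int_{Q_{s'}}\phi^2+\eta^{1/M}F(s')\Big).
\]
Taking $\eta$ to be a small multiple of $(s'-s)^{2M}$ gives
\[
F(s)\le\tfrac12F(s')+C(s'-s)^{-2M-2}\int_{Q_{s'}}\phi^2 .
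\]
The standard iteration over nested radii then bounds $D'\phi$ in $L^2$ on any smaller cylinder. Repeating the argument bounds all $x'$-derivatives. The Caccioppoli inequality and the equation bound all other derivatives in $L^2$, and Sobolev's embedding completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{pog}]
Take $\xi=e_1$, and consider a maximum point of
\[
\Theta=\log(h-v)+\log v_{11}+\tfrac12v_1^2
\]
in $\{v<h\}$. A linear change of variables that preserves the vector field $\partial_1$ makes $D^2v$ diagonal at this point. The density remains independent of $x_1$, so
\[
v^{ii}v_{ii1}=0,\qquad v^{ii}v_{ii11}=v^{ii}v^{jj}v_{ij1}^2,
\]
with summation over repeated indices. Hence
\[
0\ge v^{ii}\Theta_{ii}=-\frac n{h-v}-\frac{v^{ii}v_i^2}{(h-v)^2}+\frac{v^{ii}v^{jj}v_{ij1}^2}{v_{11}}-\frac{v^{ii}v_{11i}^2}{v_{11}^2}+v_{11}.
\]
For $i>1$, the relation $\Theta_i=0$ gives $v_i/(h-v)=v_{11i}/v_{11}$. The third term on the right therefore dominates the fourth term together with the summands $i>1$ of the second. What remains is $X^2-nX-v_1^2\le0$ for $X=(h-v)v_{11}$. This bounds $\Theta$ at its maximum, and the lemma follows.
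\end{proof}

\end{document}
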